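\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Xb}{\overline X}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{examples}[lemma]{Examples}

\begin{document}

\title[Coray bounds over arithmetic fields]{Coray bounds for varieties over arithmetic fields}
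\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the index of a variety over a $p$-adic field is computed
by closed points whose degrees are bounded uniformly in any algebraic
family. By a theorem of Voisin, this fails over general fields, already
for quartic threefolds. We also show that only finitely many sets of
splitting fields occur in a $p$-adic family, and that
Colliot-Th\'el\`ene's conjecture on rational points implies a uniform
bound for rationally connected varieties over number fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field and let $X$ be a $k$-scheme of finite type. The
\emph{index} of $X$ is the integer
$$
\ind(X)=\gcd\{[k(x):k] : x\in X \text{ closed}\}.
$$
Its definition involves points of arbitrarily large degree. For an
integer $B\geq 1$, let
$$
\ind_B(X)=\gcd\{[k(x):k] : x\in X \text{ closed},\ [k(x):k]\leq B\}.
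$$
The two numbers agree when $B$ is large, but the required size of $B$
depends on $X$. We call $B$ a \emph{Coray bound} for a collection of
varieties if $\ind(X)=\ind_B(X)$ for every member $X$ of the collection.
The name refers to the theorem of D.~Coray \cite{cor} that a smooth
cubic surface of index $1$ over a perfect field has a point of degree
$1$, $4$ or $10$. For curves of a given genus a Coray bound is provided by
the Riemann--Roch theorem, and J.-L.~Colliot-Th\'el\`ene \cite{ct}
established such bounds for del Pezzo surfaces in characteristic zero.
These results make no use of the arithmetic of $k$, and they do not
extend to higher dimensions. Indeed, C.~Voisin \cite{voi} has shown that
there exist quartic threefolds of index $1$ all of whose points of odd
degree have degree larger than any prescribed number. Her examples are
defined over fields of large transcendence degree over $\mathbb C$, and
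they leave open the question of whether Coray bounds exist over the
fields of arithmetic. In this paper we answer that question over
$p$-adic fields, for all varieties in all dimensions. Over number
fields we answer it for rationally connected varieties, subject to
Colliot-Th\'el\`ene's conjecture on their rational points.

The index of a single smooth projective variety over a $p$-adic field
can be read off from a regular model. See \cite{ctsa} and \cite{gll},
and see \cite{cv} for the finer set of degrees of closed points.
However, regular models are not known to exist in general, and a
uniform statement would require control of them as the variety
degenerates. We use no models. Instead, we study the behavior of a
first-order formula with parameters in $k$ in all finite extensions of
$k$ at once, including the wildly ramified ones. Over a number field,
every sufficiently large multiple of the index of a smooth projective
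geometrically integral variety of positive dimension is the degree of a
closed point \cite{cmp}, Theorem 2.4. Further, Y.~Liang \cite{lia} showed
how to pass from local zero-cycles to adelic points over a finite
extension. In both results the degrees obtained depend on the variety.
We follow Liang's method, and our contribution is the local statement
which makes the degree uniform.

\smallskip

Our results are the following. Let $f\colon\cX\to S$ be a morphism of
schemes of finite type over $\Z$, and write $X_s$ for its fiber over a
point $s\in S(k)$. For example, $f$ may be the family of all
hypersurfaces of a given degree and dimension. No smoothness or
properness is assumed in the first three statements.

\begin{theorem} {\rm(=Theorem \ref{coray})} For every $d\geq 1$ there
exists an integer $B$ such that $\ind(X_s)=\ind_B(X_s)$ for every prime
$p$, every extension $k/\Q_p$ of degree at most $d$ and every
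$s\in S(k)$.
\end{theorem}

Away from the residue characteristic, the bound does not depend on the
field at all.

\begin{theorem} {\rm(=Theorem \ref{tame})} There exists an integer $B$
such that, for every nonarchimedean local field $k$, of residue
characteristic $p$, and every $s\in S(k)$ with $X_s\neq\emptyset$, the
quotient $\ind_B(X_s)/\ind(X_s)$ is a power of $p$.
\end{theorem}

Over a fixed $p$-adic field we prove considerably more than a bound for
the index.

\begin{theorem} {\rm(=Theorem \ref{split})} Let $k$ be a $p$-adic field.
There exists a finite partition of $S(k)$ into semialgebraic sets such
that the set of finite extensions $L/k$ with $X_s(L)\neq\emptyset$
depends only on the part which contains $s$.
\end{theorem}

In Section 5 we take the Brauer group into account. We show that, in a
family of rationally connected varieties, every local zero-cycle of
sufficiently large degree is Brauer equivalent to an effective one, with
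a uniform threshold (Theorem \ref{eff}). This leads to the following
statement.

\begin{theorem} {\rm(=Theorem \ref{global} and Corollary \ref{globalcor})}
Let $f\colon\cX\to S$ be a smooth projective morphism of schemes of
finite type over $\Q$ with rationally connected geometric fibers, and let
$d\geq 1$. There exist integers $N_0$ and $B$ such that the following
holds for every number field $k$ of degree at most $d$ and every
$s\in S(k)$.
\begin{enumerate}
\item[(i)] For every multiple $N\geq N_0$ of $\ind(X_s)$, there exists
an extension $K/k$ of degree $N$ such that $X_s(\A_K)^{\Br}\neq\emptyset$.
\item[(ii)] If the Brauer--Manin obstruction is the only obstruction to
the Hasse principle for $X_s$ over every finite extension of $k$, then
$\ind(X_s)=\ind_B(X_s)$.
\end{enumerate}
\end{theorem}

Part (i) is unconditional. The hypothesis of (ii) is predicted by
Colliot-Th\'el\`ene's conjecture \cite{cts}, Conjecture 14.1.2, and is
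known in a number of cases (see Examples \ref{globalex}), but it is open
in general. Our constants are not explicit. Further, when $p$ is small,
we do not obtain a bound for the $p$-part of the index over
$\F_q((t))$.

\section{Preliminaries}

A \emph{local field} is nonarchimedean unless we say otherwise. A
\emph{$p$-adic field} is a finite extension of $\Q_p$, and its
\emph{degree} is its degree over $\Q_p$. For each $p$ there are only
finitely many $p$-adic fields of a given degree, up to isomorphism. The
greatest common divisor of the empty set is $0$.

A \emph{family} is a morphism $f\colon\cX\to S$ of schemes of finite type
over $\Z$. Every morphism of schemes of finite type over a field is
obtained from a family by base change, so our results apply to such
morphisms as well.

\begin{lemma}\label{D} Let $f\colon\cX\to S$ be a family. There exists an
integer $D$ such that, for every field $k$ and every $s\in S(k)$, the
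fiber $X_s$ is either empty or has a closed point of degree at most $D$.
\end{lemma}
\begin{proof} By noetherian induction, we may assume that $S$ is integral
and replace it by a dense open subscheme. If the generic fiber is empty,
then so are the fibers over some dense open subscheme. Otherwise, the
closure in $\cX$ of a closed point of the generic fiber is finite and
locally free of positive rank over some dense open subscheme.
\end{proof}

A \emph{formula} is a first-order formula in the language of rings,
without parameters unless these are mentioned. We write
$L\models\varphi(a)$ if $\varphi(a)$ holds in the field $L$. If $S$ is a
closed subscheme of $\A^n_{\Z}$ and $f\colon\cX\to S$ is a family, then
the condition $X_s(L)\neq\emptyset$ is expressed by a formula in the
coordinates of $s$ which is independent of $L$. To see this, cover
$\cX$ by finitely many affine open subschemes. The same applies to
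conditions built from finitely many families by means of logical
connectives and quantifiers over points. In all our statements we may
cover $S$ by finitely many affine open subschemes, and we will do so
without comment. If $k$ is a $p$-adic field, a subset of $k^n$ is
\emph{semialgebraic} if it is defined by a formula with parameters in
$k$ (cf.\ \cite{mac}).

We will use ultraproducts and {\L}o\'s's theorem freely. Given an
ultrafilter $\cU$, ``almost all $i$'' means all $i$ in some member of
$\cU$. A finite extension of degree $\delta$ of an ultraproduct of fields
$k_i$ is an ultraproduct of extensions of degree $\delta$ of almost all
the $k_i$, as one sees by considering structure constants.

If $(F,v)$ is a valued field, $vF$ and $Fv$ will denote its value group
and its residue field. A henselian valued field is \emph{tame} if each of
its finite extensions is defectless, has separable residue extension and
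has ramification index prime to the residue characteristic. This is so
if the residue characteristic is $0$, or if it divides the degree of no
finite extension. We need the following two forms of the
Ax--Kochen--Ershov principle. See \cite{kuh}, Theorems 7.1 and 1.4.

\begin{theorem}\label{ake} \indent
\begin{enumerate}
\item[(i)] Let $(F_1,v)$ and $(F_2,v)$ be henselian valued fields of
residue characteristic $0$ with a common valued subfield $E$ such that
$vF_1/vE$ is torsion-free. If the ordered groups $vF_1$ and $vF_2$ are
elementarily equivalent over $vE$, and the fields $F_1v$ and $F_2v$ are
elementarily equivalent over $Ev$, then $F_1$ and $F_2$ are elementarily
equivalent over $E$.
\item[(ii)] Let $(E,v)\subset(F,v)$ be tame valued fields. If $vE$ is
existentially closed in $vF$ and $Ev$ is existentially closed in $Fv$,
then $E$ is existentially closed in $F$.
\end{enumerate}
\end{theorem}

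Now let $L$ be a local field with residue field $\lambda$ and let
$\varpi$ be a uniformizer of $L$. Let $\ord$ be the normalized valuation
and, for $x\neq 0$, let $\ac_\varpi(x)\in\lambda$ be the residue class of
$x\varpi^{-\ord x}$. It will be convenient to set $\ord(0)=0$ and
$\ac_\varpi(0)=0$. We apply these maps to tuples coordinatewise.

\begin{theorem}\label{pas} {\rm(J.~Pas)} Let $\varphi(x_1,\dots,x_n)$ be
a formula. There exist an integer $p_0$, a tuple $g$ of polynomials in
$\Z[x_1,\dots,x_n]$, and finitely many pairs $(\rho_j,\sigma_j)$, where
$\rho_j$ is a formula of rings and $\sigma_j$ is a formula of ordered
groups, with the following property. For every local field $L$ of residue
characteristic greater than $p_0$, every uniformizer $\varpi$ of $L$ and
every $a\in L^n$, we have $L\models\varphi(a)$ if, and only if,
$$
\lambda\models\rho_j(\ac_\varpi g(a))\quad\text{and}\quad
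\Z\models\sigma_j(\ord g(a))
$$
for some $j$.
\end{theorem}

In residue characteristic $0$ the corresponding statement is
\cite{pas}, Theorem 4.1 (see also \cite{cl}, \S2.1), and the above form
follows by compactness. By Presburger's theorem, each $\sigma_j(y)$ may be
taken to be a Boolean combination of conditions $b\cdot y\geq c$ and
$b\cdot y\equiv c\pmod r$, where $b$ is an integral vector and $c$ and
$r\geq1$ are integers. For the formulas $\rho_j$ we will use the following
result of \cite{ax} and \cite{kie}.

\begin{theorem}\label{kiefe} {\rm(J.~Ax, C.~Kiefe)} Every formula
$\rho(x)$ is equivalent, in all finite fields of sufficiently large
cardinality, to a fixed Boolean combination of formulas
$\exists y\,(h(x,y)=0)$, where $y$ is a single variable and
$h\in\Z[x,y]$.
\end{theorem}

Finally, we recall the coarsened valuation of an ultraproduct of $p$-adic
fields, a device which goes back to \cite{ak}.

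\begin{lemma}\label{coarse} Let $p$ be a prime, let $(L_i)$ be a
collection of finite extensions of $\Q_p$, and let $F$ and $\cO$ be the
ultraproducts of the $L_i$ and of their rings of integers with respect to
an ultrafilter $\cU$. Then $\cO[1/p]$ is the ring of a henselian
valuation $w$ on $F$ with residue characteristic $0$ and divisible value
group. If every $L_i$ is equal to a fixed field $k$, then the diagonal
copy of $k$ in $F$ maps isomorphically onto $Fw$.
\end{lemma}
\begin{proof} The ring $\cO$ is a henselian valuation ring, and therefore
so is its localization $\cO[1/p]$. The latter contains $\Q$ and has
maximal ideal $\bigcap_j p^j\cO$. Normalize the valuation $v$ of each
$L_i$ by $v(p)=1$. Given $x=(x_i)\in F^*$ and $n\geq 1$, choose integers
$r_i$ such that $|v(x_i)-nr_i|\leq n$ and set $y=(p^{r_i})$. Then
$xy^{-n}$ is a unit of $\cO[1/p]$, whence $wF$ is divisible. Now assume
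that $L_i=k$ for every $i$. An element of $\cO[1/p]$ is represented by a
bounded collection $(x_i)$. Since $k$ is locally compact, this collection
converges along $\cU$ to some $c\in k$, and
$(x_i)-c\in\bigcap_j p^j\cO$.
\end{proof}

\section{The finiteness theorem}

Throughout this Section, $\varphi(x_1,\dots,x_n)$ is a formula. If $L/k$
is a field extension, we call
$$
\varphi(L)\cap k^n=\{a\in k^n : L\models\varphi(a)\}
$$
the \emph{trace} of $\varphi(L)$ on $k^n$.

\begin{theorem}\label{trace} Let $k$ be a $p$-adic field. There exists a
finite partition of $k^n$ into semialgebraic sets such that, for every
finite extension $L/k$, the trace $\varphi(L)\cap k^n$ is a union of
parts. In particular, there are only finitely many such traces.
\end{theorem}
\begin{proof} Let $I$ be the set of all finite sets of formulas in
$x_1,\dots,x_n$ with parameters in $k$. Each $i\in I$ defines a finite
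partition of $k^n$ into semialgebraic sets, two points being in the same
part when they satisfy in $k$ the same formulas of $i$. Assume that none
of these partitions has the required property. Then, for each $i$, there
exist points $a_i,a_i'\in k^n$ in the same part and a finite extension
$L_i/k$ such that
$$
L_i\models\varphi(a_i)\quad\text{and}\quad L_i\models\neg\varphi(a_i').
$$
Choose an ultrafilter $\cU$ on $I$ which contains $\{i:\psi\in i\}$ for
every formula $\psi$ with parameters in $k$. Let $K$ be the ultrapower of
$k$ and let $F\supset K$ be the ultraproduct of the $L_i$. The points
$a=(a_i)$ and $a'=(a_i')$ of $K^n$ satisfy in $K$ the same formulas with
parameters in $k$, whereas
\begin{equation}\label{contra}
F\models\varphi(a)\quad\text{and}\quad F\models\neg\varphi(a').
\end{equation}
Let $w$ be the valuation of Lemma \ref{coarse} on $F$. Its restriction to
$K$ is the valuation of that lemma for $K$. Let $E$ and $E'$ be the
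relative algebraic closures of $k(a)$ and $k(a')$ in $K$.

Since $a$ and $a'$ have the same type over $k$, there exist an elementary
extension $K^\sharp$ of $K$ and a $k$-automorphism of $K^\sharp$ which
maps $a$ to $a'$. As $K$ is relatively algebraically closed in
$K^\sharp$, this automorphism restricts to a $k$-isomorphism
$$
\iota\colon E\to E',\qquad \iota(a)=a',
$$
which preserves the truth in $K$ of all formulas with parameters in $k$.
The ring of integers of $k$ is defined by such a formula, namely
$\exists y\,(y^\ell=1+\pi x^\ell)$, where $\ell\neq p$ is a prime and
$\pi$ is a uniformizer of $k$. Thus $\iota$ respects the ultrapower of
this ring, and hence also its localization at $p$. In other words,
$\iota$ is an embedding of valued fields $(E,w)\to(F,w)$.

We now apply Theorem \ref{ake}(i) to two copies of $(F,w)$, with $E$
embedded in the first by the inclusion and in the second by $\iota$. We
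must check its three hypotheses.

First, $wE$ is divisible. Indeed, let $x\in E^*$ and $m\geq 1$. Since
$k^*/k^{*m}$ is finite, we can write $x=cy^m$ with $c\in k^*$ and
$y\in K^*$. Then $y$ is algebraic over $E$, so $y\in E$, and
$w(x)=m\,w(y)$. It follows that $wF/wE$ is torsion-free.

Second, $wF$ is a divisible ordered group. If it is nontrivial, its theory
admits elimination of quantifiers. Thus, in every case, the two copies of
$wF$ are elementarily equivalent over $wE$.

Third, since $k\subset E\subset K$, Lemma \ref{coarse} shows that $Ew=k$.
As $\iota$ is the identity on $k$, the two embeddings $Ew\to Fw$
coincide. Thus the two copies of $Fw$ are elementarily equivalent over
$Ew$.

We conclude that $F\models\varphi(a)$ if, and only if,
$F\models\varphi(\iota(a))$. This contradicts \eqref{contra}.
\end{proof}

The preceding argument gives no control on the dependence on $p$. The
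next statement supplies it.

\begin{theorem}\label{large} There exist integers $B$ and $p_0$ with the
following property. Let $k$ be a local field of residue characteristic
greater than $p_0$ and let $a\in k^n$. If $\varphi(a)$ holds in some
finite extension of $k$, then it holds in some extension of $k$ of degree
at most $B$.
\end{theorem}
\begin{proof} We will choose $p_0$ so large that the finitely many
instances of Theorems \ref{pas} and \ref{kiefe} used below apply. These
instances depend only on $\varphi$. Let $L/k$ be a finite extension such
that $L\models\varphi(a)$, let $k'$ be its maximal unramified
subextension and let $e$ be its ramification index.

We first reduce the ramification. Let $g$ and $(\rho_j,\sigma_j)$ be
attached to $\varphi$ by Theorem \ref{pas}, with each $\sigma_j$ written as
in the comment which follows that theorem. Let $r$ be a common multiple of
the moduli which occur in the $\sigma_j$, and let $c_0\geq1$ be an upper
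bound for the absolute values of the constants $c$. If $\gamma$ is an
integral vector and $e>c_0$, then the inequality $b\cdot(e\gamma)\geq c$
holds if, and only if, either $b\cdot\gamma>0$, or $b\cdot\gamma=0$ and
$c\leq 0$. Thus, for $e>c_0$, the truth of $\sigma_j(e\gamma)$ depends
only on $\gamma$ and on the class of $e$ modulo $r$. Set $B_1=c_0+r$. It
follows that, whatever the value of $e$, there exists a positive integer
$e_0\leq B_1$ such that
\begin{equation}\label{pres}
\Z\models\sigma_j(e\gamma)\iff\Z\models\sigma_j(e_0\gamma)
\end{equation}
for all $j$ and all $\gamma$.

Let $\varpi$ be a uniformizer of $L$. Since $L$ and $k'$ have the same
residue field, there exists a uniformizer $\pi$ of $k'$ such that
$\ac_\varpi(\pi)=1$. Set $L_0=k'(\varpi_0)$, where $\varpi_0^{e_0}=\pi$.
Then $L_0$ has the same residue field as $L$, and both $\ac_\varpi$ and
$\ac_{\varpi_0}$ restrict to $\ac_\pi$ on $k'$. The normalized valuations
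of $L$ and $L_0$ restrict, respectively, to $e$ and $e_0$ times that of
$k'$. Since $g(a)$ has coordinates in $k'$, Theorem \ref{pas} and
\eqref{pres} show that $L_0\models\varphi(a)$.

Next we reduce the residue degree. Let $\varphi'(x)$ be a formula which
expresses, in any field $E$, the following condition: for some
$e_0\leq B_1$ and some $c\in E$, the polynomial $T^{e_0}-c$ is irreducible
and the field $E[T]/(T^{e_0}-c)$ satisfies $\varphi(x)$. Such a formula
exists because the elements of $E[T]/(T^{e_0}-c)$ can be represented by
$e_0$-tuples in $E$. We have just shown that $k'\models\varphi'(a)$.

Let $g'$ and $(\rho_j',\sigma_j')$ be attached to $\varphi'$ by Theorem
\ref{pas}. Rewrite the $\rho_j'$ by means of Theorem \ref{kiefe}, and let
$\delta$ be an upper bound for the degrees in $y$ of the polynomials $h$
which occur. Let $\F_q$ be the residue field of $k$, set $t=[k':k]$ and
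$t_0=\gcd(t,\delta!)$, and let $k_0'$ be the unramified extension of $k$
of degree $t_0$. A polynomial over $\F_q$ of degree at most $\delta$ has a
root in $\F_{q^t}$ if, and only if, it has a root in $\F_{q^{t_0}}$. Thus
each $\rho_j'$ has the same truth value in these two fields at every tuple
from $\F_q$. Now use a uniformizer of $k$ as a uniformizer of both $k'$
and $k_0'$. The tuples $\ac g'(a)$ and $\ord g'(a)$ are the same for the
two fields, and the first has coordinates in $\F_q$. Therefore
$k_0'\models\varphi'(a)$ by Theorem \ref{pas}. By the definition of
$\varphi'$, this means that $\varphi(a)$ holds in an extension of $k$ of
degree at most $B=B_1\cdot\delta!$.
\end{proof}

\begin{corollary}\label{witness} For every $d\geq 1$ there exists an
integer $B$ with the following property. Let $p$ be any prime, let $k$ be
a $p$-adic field of degree at most $d$ and let $a\in k^n$. If
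$\varphi(a)$ holds in some finite extension of $k$, then it holds in some
extension of $k$ of degree at most $B$.
\end{corollary}
\begin{proof} Theorem \ref{large} covers all but finitely many of the
fields $k$. For each of the remaining ones, Theorem \ref{trace} shows that
finitely many extensions $L/k$ suffice to realize all the traces
$\varphi(L)\cap k^n$.
\end{proof}

\section{The index over a local field}

In this Section $f\colon\cX\to S$ is a family and $D$ is the integer of
Lemma \ref{D}. The following statement is Theorem \ref{trace} for the
formula which expresses that $X_s$ has a rational point.

\begin{theorem}\label{split} Let $k$ be a $p$-adic field. There exists a
finite partition of $S(k)$ into semialgebraic sets such that the set of
finite extensions $L/k$ with $X_s(L)\neq\emptyset$ depends only on the
part which contains $s$.\qed
\end{theorem}

\begin{corollary} Let $k$ be a $p$-adic field.
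\begin{enumerate}
\item[(i)] The function $s\mapsto\ind(X_s)$ on $S(k)$ takes finitely many
values and has semialgebraic fibers.
\item[(ii)] For every algebraic extension $M/k$ there exists a finite
subextension $M_0/k$ such that, for every $s\in S(k)$, the condition
$X_s(M)\neq\emptyset$ implies $X_s(M_0)\neq\emptyset$.
\item[(iii)] If the fibers of $f$ are smooth of pure positive dimension,
then only finitely many sets occur as the set of degrees of the closed
points of some $X_s$, where $s\in S(k)$.
\end{enumerate}
\end{corollary}
\begin{proof} Assertion (i) is clear. For (ii), consider the parts of the
partition over which the fibers have $M$-points. For each of them choose a
finite subextension of $M$ over which one of its fibers, and hence all of
them, has a point. Then let $M_0$ be the compositum of these fields. For
(iii), it suffices to check that $X_s$ has a closed point with residue
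field $L$ whenever $X_s(L)\neq\emptyset$. Choose an \'etale $k$-morphism
$U\to\A^r_k$, where $U\subset X_s$ is open and $U(L)\neq\emptyset$. The
image of $U(L)$ is open in $L^r$ and $r\geq 1$, so it contains a point
whose first coordinate generates $L$ over $k$.
\end{proof}

To bound the index we will use the following observation. Let $X_s$ be
nonempty and let $B\geq D$. Then $\ind(X_s)$ divides $\ind_B(X_s)$, and
$\ind_B(X_s)\leq D$. Thus, if a prime $\ell$ divides the quotient
$\ind_B(X_s)/\ind(X_s)$, there exists a power $r\leq D$ of $\ell$ such
that
\begin{equation}\label{bad}
\parbox{0.8\textwidth}{$X_s$ has a closed point of degree not divisible
by $r$, but every such point has degree greater than $B$.}
\end{equation}
There are only finitely many possibilities for $r$. It therefore suffices
to exclude \eqref{bad} for one $r$ at a time, by taking $B$ large.

\begin{theorem}\label{coray} For every $d\geq 1$ there exists an integer
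$B$ such that $\ind(X_s)=\ind_B(X_s)$ for every prime $p$, every $p$-adic
field $k$ of degree at most $d$ and every $s\in S(k)$.
\end{theorem}
\begin{proof} Fix a prime power $r\leq D$. Let $\varphi(s,c)$ be a formula
which expresses that $X_s$ has a rational point and that the
$r^2$-dimensional algebra with structure constants $c$ is not isomorphic
to the algebra of $r\times r$ matrices. Given $k$, let $c$ be the
structure constants of a central division $k$-algebra of degree $r$. This
algebra is split by a finite extension $L/k$ if, and only if, $r$ divides
$[L:k]$ (see \cite{ser}, XIII, \S3). Thus
$$
L\models\varphi(s,c)\iff X_s(L)\neq\emptyset\ \text{ and }\ r\nmid[L:k].
$$
An $L$-point of $X_s$ lies over a closed point whose degree divides
$[L:k]$. Hence \eqref{bad} is impossible when $B$ is at least the integer
which Corollary \ref{witness} attaches to $\varphi$ and $d$.
\end{proof}

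We now remove the restriction on the field, at the cost of ignoring the
$p$-part.

\begin{theorem}\label{tame} There exists an integer $B$ such that, for
every local field $k$, of residue characteristic $p$, and every
$s\in S(k)$ with $X_s\neq\emptyset$, the quotient
$\ind_B(X_s)/\ind(X_s)$ is a power of $p$. In particular,
$\ind(X_s)=\ind_B(X_s)$ if $p>D$.
\end{theorem}
\begin{proof} Fix a prime $\ell$ and a power $r$ of $\ell$. Assume that,
for every $i\geq 1$, there exist a local field $k_i$ of residue
characteristic different from $\ell$ and a point $s_i\in S(k_i)$ such that
\eqref{bad} holds for $X_i=X_{s_i}$ and $B=i$. Let $x_i\in X_i$ be a closed
point of degree not divisible by $r$. Choose a nonprincipal ultrafilter,
let $K$ be the ultraproduct of the $k_i$, and let $X$ be the fiber of $f$
over $(s_i)\in S(K)$. Replacing $\cX$ by an affine open subscheme which
contains the image of $x_i$ for almost all $i$, we may assume that $X$ is
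affine. It suffices to show that $X$ has a point over a finite extension
of $K$ whose degree $\delta$ is not divisible by $r$. Indeed, almost every
$X_i$ will then have a point over an extension of degree $\delta$, which
is absurd for $i>\delta$.

Let $M_i$ be the perfect closure of the fixed field of a Sylow
pro-$\ell$-subgroup of the absolute Galois group of $k_i$. Every finite
subextension of $M_i/k_i$ has degree prime to $\ell$, and every finite
extension of $M_i$ has degree a power of $\ell$. Let $M$ be the
ultraproduct of the valued fields $M_i$, with valuation $v$, and let $E$
be the relative algebraic closure of $K$ in $M$. By {\L}o\'s's theorem,
$M$ is perfect and henselian, its finite extensions have $\ell$-power
degree, and the finite subextensions of $E/K$ have degree prime to $\ell$.
The field $E$ is also perfect and henselian. An irreducible polynomial
over $E$ remains irreducible over $M$, so the finite extensions of $E$
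have $\ell$-power degree as well. Since the residue characteristic is not
$\ell$, both $E$ and $M$ are tame.

We claim that $E$ is existentially closed in $M$. By Theorem
\ref{ake}(ii), we only need to check the corresponding statements for the
residue fields and for the value groups.

The field $Kv$ is finite or pseudo-finite. The field $Ev$ is an algebraic
extension of it, and is relatively algebraically closed in $Mv$ by
Hensel's lemma. If $Kv$ is finite, then $Ev$ contains its extensions of
all degrees prime to $\ell$, and is therefore infinite. In either case
$Ev$ is perfect and pseudo-algebraically closed, whence it is
existentially closed in its regular extension $Mv$. See \cite{fj},
\S\S11.2 and 11.3.

Let $\Gamma=vK$, which is an ultrapower of $\Z$, and let $1$ denote its
least positive element. For $j$ prime to $\ell$, every polynomial of
degree $j$ over $E$ has a root in $E$. It follows that
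$vE=\Gamma\otimes\Z_{(\ell)}$. Similarly, $vM$ is the ultrapower of
$\Z_{(\ell)}$. Since $\ell\Z_{(\ell)}\cap\Z=\ell\Z$, the quotient $vM/vE$
is torsion-free. Further, $vE$ is dense in $\Gamma\otimes\Q$. To see this,
let $\gamma\in\Gamma$, $m\geq1$, and let $j\geq1$ be prime to $\ell$.
Division with remainder yields $\gamma'\in\Gamma$ such that
$|\gamma/m-\gamma'/j|<1/j$, and every positive element of
$\Gamma\otimes\Q$ exceeds $1/j$ for some such $j$. Now any finitely many
elements of $vM$ lie in a subgroup
$vE\oplus\Z\epsilon_1\oplus\dots\oplus\Z\epsilon_t$. Equations over $vE$
between these elements are preserved when the $\epsilon_\nu$ are replaced
by arbitrary elements of $vE$. Any finitely many strict inequalities
between them amount to a system of strict linear inequalities in the
$\epsilon_\nu$. This system has a solution in $\Gamma\otimes\Q$, by the
model completeness of nontrivial divisible ordered groups, and therefore
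has one in $vE$, by density. Thus $vE$ is existentially closed in $vM$,
and the claim is proved.

The $M_i$-algebra $k_i(x_i)\otimes_{k_i}M_i$ has dimension not divisible by
$r$, and its residue fields have $\ell$-power degree over $M_i$. Hence one
of these degrees is less than $r$. Thus, for some integer $b<r$, there
exists a monic polynomial $P\in M[T]$ of degree $b\geq1$ such that $X$ has
a point with values in $M[T]/(P)$. This is an existential statement with
parameters in $K$, so it also holds over $E$. Passing to an irreducible
factor of $P$, we obtain a point of $X$ over an extension of $E$ of degree
less than $r$. This extension and this point are defined over a finite
subextension $K_1$ of $E/K$. Since $[K_1:K]$ is prime to $\ell$, the
variety $X$ has a point over a finite extension of $K$ whose degree is not
divisible by $r$, as required.
\end{proof}

\begin{examples}\indent
\begin{enumerate}
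\item[(a)] Let $f$ be the family of quartic hypersurfaces in
$\mathbb P^4$. We may take $D=4$, and the index divides $4$. Thus there
exists an absolute constant $B$ such that a quartic threefold with a
point of odd degree, over $\Q_2$ or over any local field of odd residue
characteristic, has a point of odd degree at most $B$. Compare
\cite{voi}.
\item[(b)] By \cite{kmm}, smooth Fano varieties of a given dimension over
fields of characteristic $0$ admit pluri-anticanonical embeddings of
bounded degree. They are therefore fibers of a single family, whose base
is an open subscheme of a finite union of Hilbert schemes. Thus they admit
a Coray bound over all $p$-adic fields of bounded degree.
\end{enumerate}
\end{examples}

\begin{remark} Theorem \ref{split} is false over $\F_p((t))$, as the
family $y^p-y=s$ shows. It is also false over the completion of the
maximal unramified extension of $\Q_p$, as the family $y^p=s$ shows. We do
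not know whether Coray bounds exist for every family over these two
fields.
\end{remark}

\section{Brauer groups and number fields}

In this Section $f\colon\cX\to S$ is a smooth projective morphism of
schemes of finite type over $\Q$ whose geometric fibers are rationally
connected. We fix an integer $d\geq1$ and an integer $D$ as in Lemma
\ref{D}. If $X$ is a fiber of $f$ over a field $k$, we write $\Xb$ for its
base change to an algebraic closure of $k$ and $\Br_0X$ for the image of
$\Br k$ in $\Br X$. Recall that $\Xb$ is simply connected and that
$H^i(\Xb,\cO)=0$ for $i>0$.

If $k$ is a local field of characteristic $0$, possibly archimedean, there
is a pairing
$$
\Br X\times Z_0(X)\to\Q/\Z
$$
given on closed points by $\langle\alpha,x\rangle=\inv_{k(x)}\alpha(x)$.
We have $\langle\alpha,x\rangle=0$ if, and only if, $\alpha(x)=0$. For
$c\in\Br k$ we have $\langle c,z\rangle=\deg(z)\inv_k(c)$. Two zero-cycles
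are \emph{Brauer equivalent} if they have the same degree and the same
pairing with every element of $\Br X$.

\begin{theorem}\label{detect} For every $m\geq 1$ there exists an integer
$B$ with the following property. Let $p$ be any prime, let $k$ be a
$p$-adic field of degree at most $d$, let $s\in S(k)$ and let
$\alpha\in(\Br X_s)[m]$. If $\alpha(x)\neq 0$ for some closed point $x$ of
$X_s$, then $\alpha(x)\neq0$ for some closed point $x$ of degree at most
$B$.
\end{theorem}
\begin{proof} Assume that, for every $i\geq1$, there is a counterexample
$(k_i,s_i,\alpha_i)$ to the statement with $B=i$. Write $X_i=X_{s_i}$,
choose a nonprincipal ultrafilter and let $K$ be the ultraproduct of the
$k_i$. We will show that almost all the $\alpha_i$ belong to a single
algebraic family of Brauer classes.

We first note that $K$ has cohomological dimension at most $2$. Suppose
that almost all the $k_i$ have the same residue characteristic. Then
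almost all of them are isomorphic to one field $k$. By Lemma
\ref{coarse}, $K$ is henselian with residue field $k$, of characteristic
$0$, and divisible value group. Thus $K$ and $k$ have the same absolute
Galois group. In the remaining case, the ultraproduct of the valuations of
the $k_i$ is a henselian valuation whose residue field is pseudo-finite of
characteristic $0$ and whose value group is an ultrapower of $\Z$. The
absolute Galois group of $K$ is then an extension of $\widehat\Z$ by
$\widehat\Z$.

By smooth and proper base change, $f_*\mu_m=\mu_m$, $R^1f_*\mu_m=0$, and
$R^2f_*\mu_m$ is represented by a finite \'etale $S$-scheme $S'$. For every
$S$-scheme $T$, the Leray spectral sequence yields an exact sequence
\begin{equation}\label{leray}
H^2(T,\mu_m)\to H^2(\cX_T,\mu_m)\to\Hom_S(T,S')\to H^3(T,\mu_m)
\end{equation}
which is functorial in $T$. Lift $\alpha_i$ to a class in
$H^2(X_i,\mu_m)$ and let $s_i'\in S'(k_i)$ be the image of this class. The
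points $s_i'$ define a point $s'\in S'(K)$, whose image in $H^3(K,\mu_m)$
is zero by the preceding paragraph. Since \'etale cohomology commutes with
filtered unions of rings, there exists a finitely generated
$\Q$-subalgebra $R\subset K$ such that $s'$ factors through
$T=\Spec R$ and the resulting element of $\Hom_S(T,S')$ comes from
$H^2(\cX_T,\mu_m)$. Let $\beta\in H^2(\cX_T,\mathbb G_m)$ be the image of
such a lifting.

For almost all $i$, the inclusion $R\subset K$ yields a point
$t_i\in T(k_i)$ lying over $s_i'$. By \eqref{leray} for $\Spec k_i$, we
have $\alpha_i=t_i^*\beta+c_i$ in $\Br X_i$ for some
$c_i\in(\Br k_i)[m]$. Each $c_i$ is the class of a central simple
$k_i$-algebra of degree $m$. After enlarging $R$, the ultraproduct of
these algebras descends to an Azumaya $R$-algebra. Adding its class to
$\beta$, we may assume that
$$
\alpha_i=t_i^*\beta\quad\text{for almost all }i.
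$$
Since $\cX_T$ is quasi-projective and $\beta$ is torsion, Gabber's theorem
(see \cite{cts}, \S4.2) shows that $\beta$ is the class of a
Severi--Brauer scheme $P\to\cX_T$.

Now let $\varphi(t)$ be a formula which expresses, in any field $L$ of
characteristic $0$, that some $L$-point of $\cX_T$ over $t\in T(L)$ does
not lift to $P(L)$. For a finite extension $L/k_i$, we have
$L\models\varphi(t_i)$ if, and only if, $\alpha_i(x)\neq0$ for some
$x\in X_i(L)$. By Corollary \ref{witness}, there exists an integer $B$
such that almost every $\alpha_i$ is nonzero at a closed point of degree
at most $B$. For $i>B$ this contradicts the choice of $\alpha_i$.
\end{proof}

\begin{lemma}\label{exp} There exists an integer $m_0\geq1$ such that, for
every field $k$ of characteristic $0$ and every $s\in S(k)$, the group
$\Br X_s/\Br_0X_s$ is finite and annihilated by $m_0$.
\end{lemma}
\begin{proof} Set $X=X_s$. The group $\Pic\Xb$ is free of rank
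$b_2(\Xb)$, and $\Br\Xb$ is isomorphic to the torsion subgroup of the third
integral cohomology group of a complex fiber of $f$. See \cite{cts},
Chapter 5. These invariants take only finitely many values, since $f$ is
smooth and proper and $S$ is of finite type. The kernel of
$\Br X/\Br_0X\to\Br\Xb$ embeds in $H^1(k,\Pic\Xb)$. The latter group is
finite and annihilated by the order of the image of the Galois group in
$\mathrm{GL}(\Pic\Xb)$. By Minkowski's theorem, this order is bounded in
terms of $b_2(\Xb)$.
\end{proof}

\begin{theorem}\label{eff} There exists an integer $N_0\geq1$ with the
following property. Let $k$ be $\mathbb R$, $\mathbb C$ or a $p$-adic
field of degree at most $d$, for any $p$, and let $s\in S(k)$. Then every
zero-cycle on $X_s$ of degree at least $N_0$ is Brauer equivalent to an
effective zero-cycle.
\end{theorem}
\begin{proof} Set $X=X_s$, $m_1=2m_0$ and $m=m_1\cdot D!$. The group
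$\Br k$ is either divisible or annihilated by $2$, so Lemma \ref{exp}
yields
\begin{equation}\label{dec}
\Br X=(\Br X)[m_1]+\Br_0X.
\end{equation}
By \eqref{leray}, the order of $(\Br X)[m]$ is at most
$m\cdot|H^2(\Xb,\mu_m)|$. It is therefore bounded by an integer $h$ which
depends only on $f$. Let $H$ be the image of the homomorphism
$$
\theta\colon Z_0(X)\to\Z/m\times\Hom((\Br X)[m],\Q/\Z),\qquad
z\mapsto(\deg z,\langle-,z\rangle).
$$
Then $|H|\leq mh$. Let $B\geq 2$ be as in Theorem \ref{detect} for $m$. We
claim that $H$ is generated by the images of the closed points of degree
at most $B$. This is clear if $k$ is archimedean. If $k$ is $p$-adic, the
first component of $\theta$ is determined by the second, as one sees by
pairing with the constant class of invariant $1/m$. Thus, if the claim
were false, duality for finite abelian groups would yield a class
$\alpha\in(\Br X)[m]$ which vanishes at every closed point of degree at
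most $B$ but not at every closed point. This contradicts Theorem
\ref{detect}.

Set $N_0=mhB$ and let $z$ be a zero-cycle of degree $N\geq N_0$. In a
finite abelian group $H$, every element is a sum of fewer than $|H|$
members of any given generating set, repetitions being allowed. Hence
there exists an effective zero-cycle $z'$ of degree at most $N_0$ such
that $\theta(z')=\theta(z)$. Let $x_0$ be a closed point of degree at most
$D$. Since $N-\deg z'$ is a nonnegative multiple of $m$, it is equal to
$n\deg x_0$ for some nonnegative multiple $n$ of $m_1$. The effective
zero-cycle $z'+nx_0$ has degree $N$ and has the same pairing as $z$ with
every element of $(\Br X)[m_1]$. By \eqref{dec}, it is Brauer equivalent
to $z$.
\end{proof}

We now pass to number fields. The proof of the next theorem is Liang's
argument \cite{lia}, with Theorem \ref{eff} as its local input. We will
use \cite{lia}, Proposition 3.1.1, which asserts the following. If $X$ is
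a smooth projective rationally connected variety over a number field $k$,
there exists a finite extension $k'/k$ such that
\begin{equation}\label{liang}
\Br X/\Br_0X\to\Br X_K/\Br_0X_K
\end{equation}
is an isomorphism for every finite extension $K/k$ which is linearly
disjoint from $k'$.

\begin{theorem}\label{global} Let $N_0$ be as in Theorem \ref{eff}. Let
$k$ be a number field of degree at most $d$, let $s\in S(k)$ and let
$N\geq N_0$ be a multiple of $\ind(X_s)$. Then there exists an extension
$K/k$ of degree $N$ such that $X_s(\A_K)^{\Br}\neq\emptyset$.
\end{theorem}
\begin{proof} Set $X=X_s$ and let $z$ be a zero-cycle of degree $N$ on
$X$. Choose classes $\alpha_1,\dots,\alpha_r\in\Br X$ which generate
$\Br X/\Br_0X$. Let $\Sigma$ be a finite set of places of $k$, containing
the archimedean ones, with the following properties: $X$ has a smooth
projective model over the ring of $\Sigma$-integers, the $\alpha_j$ extend
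to this model, and $X(k_v)\neq\emptyset$ for every $v\notin\Sigma$. For
$v\notin\Sigma$, each $\alpha_j$ vanishes at every point of $X$ with
values in a finite extension of $k_v$. Thus, by global reciprocity,
\begin{equation}\label{rec}
\sum_{v\in\Sigma}\langle\alpha_j,z\rangle_v=0\qquad(1\leq j\leq r).
\end{equation}

For each $v\in\Sigma$, Theorem \ref{eff} yields an effective zero-cycle
$z_v$ of degree $N$ on $X_{k_v}$ which is Brauer equivalent to $z$. Write
$z_v$ as a sum of closed points, with repetitions, and let $A_v$ be the
product of their residue fields. Then $A_v$ is an \'etale $k_v$-algebra of
degree $N$, and $z_v$ defines a point of $X(A_v)$. Let $k'$ be as in
\eqref{liang} and let $v_0\notin\Sigma$ be a place which splits completely
in $k'$. Let $A_{v_0}$ be the unramified extension of $k_{v_0}$ of degree
$N$.

For $v\in\Sigma\cup\{v_0\}$, write $A_v=k_v[T]/(P_v)$ with $P_v$ monic and
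separable of degree $N$. By weak approximation and Krasner's lemma, there
exists a monic polynomial $P\in k[T]$ of degree $N$ such that
$k_v[T]/(P)\simeq A_v$ for all these $v$. Since $k'$ embeds in $k_{v_0}$
over $k$, the polynomial $P$ is irreducible over $k'$. Thus $K=k[T]/(P)$
is a field of degree $N$ over $k$ which is linearly disjoint from $k'$.

The points of $X(A_v)$ constructed above give points $x_w\in X(K_w)$ for
all places $w$ of $K$ lying over $\Sigma$. For the other places $w$,
choose $x_w\in X(K_w)$ arbitrarily. By \eqref{rec},
$$
\sum_w\inv_w\alpha_j(x_w)=\sum_{v\in\Sigma}\langle\alpha_j,z_v\rangle_v
=\sum_{v\in\Sigma}\langle\alpha_j,z\rangle_v=0 .
$$
By \eqref{liang}, the group $\Br X_K$ is generated by the $\alpha_j$ and
the constant classes. Therefore $(x_w)\in X(\A_K)^{\Br}$.
\end{proof}

\begin{corollary}\label{globalcor} Let $k$ be a number field of degree at
most $d$ and let $s\in S(k)$. Assume that, for every finite extension
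$K/k$, the condition $X_s(\A_K)^{\Br}\neq\emptyset$ implies
$X_s(K)\neq\emptyset$. Then $X_s$ has a point over an extension of $k$ of
degree $N$ for every multiple $N\geq N_0$ of $\ind(X_s)$, and
$$
\ind(X_s)=\ind_B(X_s)\quad\text{for }B=N_0+2D.
$$
\end{corollary}
\begin{proof} The first assertion is immediate from the theorem. Set
$I=\ind(X_s)$, so that $I\leq D$, and let $N$ be the least multiple of $I$
such that $N\geq N_0$. Then $X_s$ has closed points whose degrees divide
$N$ and $N+I$, respectively. Both degrees are at most $N_0+2D$, and their
greatest common divisor divides $I$.
\end{proof}

\begin{examples}\label{globalex} The hypothesis of the corollary is known,
and the Coray bound is therefore unconditional, when the fibers of $f$
are of one of the following types.
\begin{enumerate}
\item[(a)] Smooth hypersurfaces of degree $e\geq2$ in $\mathbb P^n$, where
$n+1>(e-1)2^e$. See \cite{ski}.
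\item[(b)] Ch\^atelet surfaces. See \cite{ctssd}.
\item[(c)] Smooth compactifications of homogeneous spaces of connected
linear algebraic groups with connected geometric stabilizers. See
\cite{bor}.
\end{enumerate}
\end{examples}

\begin{remarks}\indent
\begin{enumerate}
\item[(a)] For a smooth quartic threefold $X$ we have
$\Br X_K=\Br_0X_K$ for every $K$, so the hypothesis of the corollary is
simply the Hasse principle. Consequently, if the phenomenon of
\cite{voi} occurred for smooth quartic threefolds over number fields of
bounded degree, then the Hasse principle would fail for some smooth quartic
threefold over some number field.
\item[(b)] Voisin also shows in \cite{voi} that, on a Fano variety over a
general field, there need not exist an integer beyond which all
zero-cycles are rationally equivalent to effective ones. Theorem
\ref{eff} is a positive statement of this kind over local fields, for
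Brauer equivalence. We do not prove its analog for rational equivalence.
\end{enumerate}
\end{remarks}

\end{document}
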